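\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}

\newcommand{\bA}{\mathbf{A}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\ini}{\operatorname{in}}
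\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[Canonical resolution with elementary complexity]{Canonical resolution of singularities with elementary complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bierstone, Grigoriev, Milman and W{\l}odarczyk bounded the complexity of canonical resolution in dimension $m$ by a function of Grzegorczyk's class $\cE^{m+3}$. We construct a different canonical algorithm, again by blow-ups with smooth centers, which principalizes ideals and desingularizes embedded varieties with complexity in $\cE^3$, the dimension being counted among the variables. For principalization this class is optimal. We also obtain a canonical resolution of arbitrary marked ideals with complexity in $\cE^4$, and in $\cE^3$ once the dimension and the mark are fixed.
\end{abstract}
\maketitle
\tableofcontents
\addtocounter{section}{-1}

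\section{Introduction}

We study the complexity of resolution of singularities in characteristic zero, in the form established by Hironaka \cite{Hir} and made canonical by Villamayor \cite{Vi}, Bierstone--Milman \cite{BM} and W{\l}odarczyk \cite{Wlod}: a sequence of blow-ups with smooth centers which commutes with smooth morphisms. Bierstone, Grigoriev, Milman and W{\l}odarczyk \cite[\S6.4]{BGMW} proved that in each fixed dimension $m$ a marked ideal can be resolved with complexity in Grzegorczyk's class $\cE^{m+3}$. They deduced the same bound for principalization and desingularization. Their recent paper \cite{BGMW2} has the same number of nested recursions, and to our knowledge this is the best general bound for canonical resolution. Elementary bounds were known in special situations, such as the monomial case of \cite{Blanco}. Weighted blow-ups \cite{ATW24,McQ,Brais} are much faster in practice, but they pass from varieties to stacks.

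The class grows with $m$ for the following reason. Each drop of the order of an ideal calls for a resolution in dimension $m-1$. The number of drops is not bounded in terms of $m$, and each call receives the enlarged output of the preceding one.

Our principal result (Theorem \ref{th:princ}) is that canonical principalization and embedded desingularization by smooth blow-ups can be carried out with complexity in $\cE^3$. Thus one tower of exponentials, of fixed height, serves in all dimensions. For arbitrary marked ideals we replace $\cE^{m+3}$ by $\cE^4$ (Theorem \ref{th:marked}). The bounds concern a new algorithm; we do not improve the estimate for the classical sequence of blow-ups.

The idea is to differentiate only along vector fields $\rho\partial$, where $\partial$ is a vector field on the original variety $X$ and $\rho$ is an exceptional monomial. Every subvariety of maximal contact is then cut out by derivatives of an ideal on $X$, so all of them can be listed before the first blow-up. From this list we build, by generic projection, ideals $\cJ_1,\dots,\cJ_m$ on $X$ with two properties. The ideal $\cJ_c$ always provides maximal contact in codimension $c$. Once $\cJ_{c+1}$ has become a monomial, the coefficients on that maximal contact are monomials too. We can therefore treat $\cJ_m,\dots,\cJ_1$ in turn, with no recursive call.

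\begin{remarks}
(1) Several ingredients are borrowed. Derivative ideals and maximal contact are due to Hironaka and Giraud \cite{Gi}. Preparation by projections goes back to Jung and to Zariski's equisingularity theory \cite{Za}. We use the intersection procedure of St\"uckrad--Vogel \cite{SV} and the classical Chow equations of a cycle. The role of $\rho$ was suggested by the balls in Lipschitz and non-archimedean stratifications \cite{Mo,Ha}. Ideals generated by coordinates and fractional monomials are the centers of \cite{ATW20}. Step B below is the toric procedure of De Concini--Procesi \cite{DP} and Goward \cite{Go}.

(2) We do not prove that marked ideals can be resolved in $\cE^3$ when the dimension or the mark varies. We also do not obtain a bound polynomial in the degree, nor treat the strong desingularization in which all centers lie in the strict transforms.
\end{remarks}

Section 1 states the theorems. Section 2 constructs the ideals $\cJ_c$ and proves their local properties. Section 3 describes the algorithms. Section 4 bounds the multiplicities and the number of blow-ups, and Section 5 bounds the complexity.

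\section{Formulation of the resolution theorems}

The ground field $k$ is algebraically closed of characteristic zero. Smooth varieties have pure dimension and may be disconnected. Points are closed points. An ideal is \emph{nonzero} if it is nonzero on every component. We write snc for simple normal crossings.

A \emph{marked ideal} $(X,\cI,E,\mu)$ consists of a smooth variety $X$, an ideal sheaf $\cI$, an ordered snc collection $E$ of smooth divisors, and an integer $\mu\ge1$, the \emph{mark}. Its \emph{support} is $\{x\mid\ord_x\cI\ge\mu\}$. A \emph{multiple blow-up} is a sequence of blow-ups whose centers are smooth, lie in the current support and have snc with the current $E$. After each one, the pull-back of the ideal is divided by the $\mu$-th power of the exceptional divisor, and this divisor is appended to the strict transform of $E$. A \emph{resolution} is a multiple blow-up ending with empty support. As in \cite{BGMW}, centers may be disconnected or have codimension one.

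A rule producing sequences of blow-ups is \emph{canonical} if it commutes with extensions and automorphisms of the ground field, and with smooth morphisms up to deletion of blow-ups with empty center.

For complexity statements, $X$ has dimension $m$ and is given by $q$ affine charts, each closed in $\bA^n$. On each chart the ideals of $X$, of the divisors in $E$, the ideal $\cI$ and the transition maps are given by at most $l$ polynomials of degree at most $d$, where $d\ge2$. Their coefficients are integers of bit size at most $b$. The \emph{complexity is in $\cE^j$} if it is at most $b^{O(1)}\mathcal F$, where $\mathcal F\in\cE^j$ is a function of all the other parameters, including $m$ unless we say that $m$ is fixed.

\begin{theorem}[Order reduction]\label{th:order}
Let $\cI$ be a nonzero ideal on a smooth variety $X$ with an snc divisor $E$, and let $\theta\ge1$ be an integer. There is a canonical sequence of blow-ups $X=X_0\leftarrow\dots\leftarrow X_r$ with the following properties.
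\begin{enumerate}
\item The centers are smooth, lie over $\{\ord_x\cI\ge\theta\}$, and have snc with the union of the exceptional divisors and the strict transform of $E$. The ideal $\cI\cO_{X_r}$ is the product of a monomial in the exceptional divisors and an ideal of order less than $\theta$ everywhere.
\item If $4\mu\le\theta$, the sequence is a multiple blow-up of $(X,\cI,E,\mu)$.
\item If on each chart the ideal of $X$, the ideal $\cI$ and the ideal $\cI_E$ of the union of $E$ are generated in degree at most $d$, then
$$r\le 2^{2^{\Delta}},\qquad \Delta=d^{\,2^{O(mn)}}.$$
\item The complexity is in $\cE^3$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Principalization and embedded desingularization]\label{th:princ}
The following can be achieved by canonical sequences of blow-ups, with smooth centers having snc with the exceptional divisor, and with complexity in $\cE^3$.
\begin{enumerate}
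\item A nonzero ideal $\cI$ on $X$ becomes a monomial in the exceptional divisors. All centers lie over $V(\cI)$.
\item The strict transform of a reduced subvariety $Y\subset X$ of pure positive codimension becomes smooth and transversal to the exceptional divisor. All centers lie over the singular locus of $Y$.
\end{enumerate}
No principalization by smooth blow-ups has length bounded by a function of $\cE^2$, even for a fixed $m\ge2$.
\end{theorem}

\begin{theorem}[Marked ideals]\label{th:marked}
There is a canonical resolution of marked ideals with complexity in $\cE^4$. For fixed $m$ and $\mu$ its complexity is in $\cE^3$. For $\mu=1$ and $E=\emptyset$ it also commutes with closed embeddings of smooth ambient varieties.
\end{theorem}

We do not claim this last property for the sequences of Theorem \ref{th:princ}.

\section{Chow ideals, rescaled derivatives and maximal contact}

\subsection{Chow ideals}

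Let $X\subset\bA^n$ be smooth and closed, of dimension $m$. Fix an algebraically closed field $\Omega$ of infinite transcendence degree over $k$. A \emph{generic element} of an ideal $\fa\subset\cO(X)$ is a linear combination of chosen generators of $\fa$, with coefficients in $\Omega$ which are algebraically independent over $k$ and all previous choices. For such an element $g$ and a cycle $Z=\sum n_VV$ on $X_\Omega$, put
$$\fa\cdot Z=\sum_{V\not\subset V(\fa)}n_V\operatorname{div}(g_{|V}).$$
A list $\mathbf a=(\fa_1,\dots,\fa_c)$, $c\ge1$, gives an effective cycle $Z(\mathbf a)=\fa_c\cdots\fa_1\cdot X$ of pure codimension $c$.

Choose generic linear forms $\ell=(\ell_0,\dots,\ell_{m-c})$ on $\bA^n$. The map $\ell$ is finite on $Z(\mathbf a)$, and $\ell_*Z(\mathbf a)$ is the divisor of a polynomial $P$. Put $F=P\circ\ell$. If $Z(\mathbf a)=0$, in particular if $c>m$, put $F=1$. Write $F=\sum\omega_iF_i$, with $F_i\in\cO(X)$ and with $\omega_i\in\Omega$ linearly independent over $k$.

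\begin{definition}
The \emph{Chow ideal} $\Ch(\mathbf a)$ is the integral closure of the ideal generated by the $F_i$.
\end{definition}

It is nonzero, since $\ell$ is dominant on every component of $X$.

\begin{lemma}\label{le:chow}
The ideal $\Ch(\mathbf a)$ does not depend on the generators or on the embedding, and its formation commutes with smooth morphisms. In particular it is defined on every smooth variety.
\end{lemma}

\begin{proof}
Let $\gamma\colon(T,0)\to(X,x)$ be a morphism from a smooth connected pointed curve, with $F\circ\gamma\ne0$. Let $(A,\fm)$ be the local ring of $X\times T$ at $(x,0)$, and let $\mathfrak g\subset A$ be the ideal of the graph of $\gamma$. Form the cycle of the list $(\fa_1,\dots,\fa_c,\mathfrak g,\dots,\mathfrak g)$, of length $m+1$, in the local ring $A(\lambda)=A[\lambda]_{\fm A[\lambda]}$. Here $\lambda$ denotes all the generic coefficients. The result is a multiple $\chi$ of the closed point.

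The functions $\ell_i-\ell_i\circ\gamma$ are generic elements of $\mathfrak g$. They cut $Z(\mathbf a)\times T$ properly, because $F\circ\gamma\ne0$. The generic linear space $\ell=\ell(x)$ has codimension greater than $\dim Z(\mathbf a)$, so it meets $Z(\mathbf a)$ at most in $x$. The projection formula for $\ell\times\mathrm{id}$ therefore gives
$$\chi=\ord_0(F\circ\gamma)=\ord_0\gamma^*\Ch(\mathbf a).$$

The number $\chi$ does not depend on the generators. Indeed, adjoining a generator $\sum h_if_i$ to generators $f_i$ replaces $\sum\lambda_if_i$ by $\sum(\lambda_i+\lambda_0h_i)f_i$. The substitution $\lambda_i\mapsto\lambda_i+\lambda_0h_i$ is an $A$-automorphism of $A(\lambda,\lambda_0)$, and carries one construction to the other. Also $\chi$ is unchanged by an \'etale local extension of $A$, since flat pull-back commutes with taking divisors. An integrally closed ideal is determined by its orders along curves not contained in a given nowhere dense closed set, and it remains integrally closed under smooth pull-back. This proves independence of the choices and compatibility with \'etale maps.

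It remains to consider a projection $X\times\bA^h\to X$. The cycle is $Z(\mathbf a)\times\bA^h$. The span of $m-c+1+h$ generic linear forms on $\bA^{n+h}$ meets the space of forms on $\bA^n$ in a generic subspace of dimension $m-c+1$. Hence $F$ is the pull-back of the corresponding function on $X$.
\end{proof}

\subsection{Rescaled derivatives}

A \emph{model} $(X',\rho)$ is a composite $\pi\colon X'\to X$ of blow-ups with smooth centers, with snc exceptional divisor $D$, together with an effective divisor whose support is $D$. We denote a local equation of the latter by $\rho$. We require that for every local vector field $\partial$ on $X$ the field $\rho\partial$ be regular on $X'$ and tangent to $D$. The pair $(X,1)$ is a model. The following operations produce \emph{later} models.
\begin{enumerate}
\item[(A)] Blow up a smooth center having snc with $D$, and multiply the pull-back of $\rho$ by the equation of the new exceptional divisor.
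\item[(B)] Blow up components of the intersection of two exceptional divisors, and pull back $\rho$.
\end{enumerate}
In both cases the required fields lift, because they come from fields tangent to $D$ and to the center. A \emph{monomial} will mean a unit times a monomial in local equations $e_1,\dots,e_s$ of the components of $D$.

For a nonzero ideal $\cJ$ on $X$, let $\cD^a\cJ$ be generated by the derivatives of order at most $a$ of its sections. On a model put
$$\cJ_{[a]}=\rho^a(\cD^a\cJ)\cO_{X'},\qquad \cJ^\rho=\sum_{a\ge0}\cJ_{[a]}.$$
If $\cJ^\rho$ is principal at $y$, it equals one of the summands there, and we set
$$\nu_\cJ(y)=\min\{a\mid \cJ_{[a]}=\cJ^\rho\text{ at }y\}.$$
Outside $D$ this is the usual order.

Choose \'etale coordinates at $\pi(y)$, with dual fields $\partial_j$, and put $\delta_j=\rho\partial_j$. Since $\delta_j\rho\in(\rho)$, the Leibniz rule gives
\begin{equation}\label{eq:leibniz}
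\cJ_{[a]}+\sum_j\cO_{X'}\,\delta_j(\cJ_{[a]})=\cJ_{[a]}+\cJ_{[a+1]}.
\end{equation}
We also use the Taylor homomorphism
$$\tau\colon\cO_{X,\pi(y)}\to\cO_{X',y}[[\xi_1,\dots,\xi_m]],\qquad \tau(f)=\sum_\alpha\rho^{|\alpha|}\frac{\partial^\alpha f}{\alpha!}\,\xi^\alpha .$$
The coefficients of degree at most $a$ of the series $\tau(f)$, $f\in\cJ$, generate $\cJ_{[0]}+\dots+\cJ_{[a]}$. So if $\cJ^\rho=(u)$ at $y$, then $\nu_\cJ(y)$ is the order of the ideal $\ini_y\cJ\subset k[[\xi]]$ generated by the residues of the $\tau(f)/u$.

\begin{lemma}\label{le:nu}
Suppose that $\cJ^\rho=(u)$ at $y$.
\begin{enumerate}
\item If $\ord_{\pi(y)}\cJ\le N$, then $\nu_\cJ(y)\le N$ and $u$ is a monomial dividing $\rho^N$. The ideal $u^{-1}\cJ\cO_{X'}$ has order at most $\nu_\cJ(y)$ at $y$.
\item If $\cJ=\cJ'\cJ''$, then $\cJ'^\rho$ and $\cJ''^\rho$ are principal at $y$, and $\ini_y\cJ=\ini_y\cJ'\cdot\ini_y\cJ''$. In particular $\nu_\cJ=\nu_{\cJ'}+\nu_{\cJ''}$.
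\item $\nu_\cJ\le\nu_\cJ(y)$ near $y$. If $y'$ lies over $y$ on a later model and $\nu_\cJ(y')$ is defined, then $\nu_\cJ(y')\le\nu_\cJ(y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We have $\cJ_{[a]}=(\rho^a)$ for $a\ge N$, which gives the first sentence. By \eqref{eq:leibniz}, at most $\nu_\cJ(y)$ derivations applied to a suitable element of $u^{-1}\cJ\cO_{X'}$ give a unit.

(2) Clearly $\cJ^\rho\subset\cJ'^\rho\cJ''^\rho$. By Gauss's lemma applied to $\tau$, these ideals have the same order along every prime divisor. Hence $\cJ'^\rho\cJ''^\rho\subset(u)$, so equality holds and both factors are invertible. The rest follows since $\tau$ is multiplicative.

(3) Put $\nu=\nu_\cJ(y)$. The equality $\cJ_{[\nu]}=\cJ^\rho$ holds near $y$. On a later model $(X'',\rho w)$ we have $\cJ^{\rho w}=\sum w^a\cJ_{[a]}\cO_{X''}$, and the terms with $a>\nu$ are contained in the term with $a=\nu$.
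\end{proof}

\subsection{The auxiliary ideals and maximal contact}

For an ideal $\cK$ and $\nu\ge1$, let $\cB_\nu(\cK)$ be the list consisting of the ideals $\cD^a\cK$, $0\le a\le\nu$, and the ideals
\begin{equation}\label{eq:compare}
(\cD^{a'}\cK)^{a''-a}+(\cD^{a}\cK)^{a''-a'}(\cD^{a''}\cK)^{a'-a},\qquad 0\le a<a'<a''\le\nu .
\end{equation}
Given $(X,\cI,E)$ as in Theorem \ref{th:order}, put $\cJ_1=\cK_1=\cI\cdot\cI_E$ and
$$\cJ_{c+1}=\prod_{\nu\ge1}\ \prod_{\fb\in\cB_\nu(\cK_c)}\Ch(\underbrace{\cD^{\nu-1}\cK_c,\dots,\cD^{\nu-1}\cK_c}_{c},\fb),\qquad \cK_{c+1}=\cK_c\,\cJ_{c+1}.$$
The factors with index $\nu$ are trivial where $\ord\cK_c<\nu$, so the product is finite. These ideals commute with smooth morphisms by Lemma \ref{le:chow}, and $\cJ_c=\cO_X$ for $c>m$. From now on $N\ge1$ is an upper bound for the order of $\cK_m$ on $X$.

\begin{lemma}\label{le:contact}
Let $1\le c\le m$ and $\cK=\cK_c$. Let $y$ be a point of a model at which $\cK^\rho=(u)$, $\nu_{\cJ_c}(y)>0$, and $\cJ_{c+1}\cO_{X'}$ is generated by a monomial dividing $\rho^N$. Put
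$$\nu=\nu_\cK(y),\qquad \fk_a=u^{-1}\cK_{[a]}.$$
Then there are $z_1,\dots,z_c\in\fk_{\nu-1}$ such that, at $y$:
\begin{enumerate}
\item the matrix $(\delta_jz_i(y))$ has rank $c$, and so $H=V(z_1,\dots,z_c)$ is smooth and transversal to $D$;
\item each $\fb\in\cB_\nu(\cK)$ pulls back on $H$ either to zero or to the ideal of a monomial dividing $\rho^N$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $X$ affine. Put $x=\pi(y)$.

\emph{The number of tangent directions.} Elements of $\fk_{\nu-1}$ vanish at $y$, so the map $z\mapsto\sum_j\delta_jz(y)\,\xi_j$ is $\cO_{X',y}$-linear on $\fk_{\nu-1}$. Let $W$ be its image. For $z=\rho^{\nu-1}g/u$ with $g\in\cD^{\nu-1}\cK$ we have $\delta_jz(y)=(\rho^\nu\partial_jg/u)(y)$. Thus $W$ contains all derivatives of order $\nu-1$ of the initial forms of degree $\nu$ of $\ini_y\cK$. These forms therefore lie in $\Sym W$, and so do their factors. By Lemma \ref{le:nu}(2), for every factor $\cJ$ of $\cK$ the initial forms of lowest degree of $\ini_y\cJ$ lie in $\Sym W$.

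We claim that $\dim W\ge c$. For $c=1$ this holds because $\nu>0$. For $c>1$ some factor $\cJ=\Ch(\mathbf a)$ of $\cJ_c$, with $\mathbf a$ of length $c$, has $\nu_\cJ(y)>0$. Let $\cJ^\rho=(u')$, and let $F=P\circ\ell=\sum\omega_iF_i$ be the function attached to $\mathbf a$. Integral dependence gives $\cJ^{h+1}=(F_i)_i\,\cJ^h$ for some $h$. Applying $\tau$ and taking orders, we see that the residues of the $\tau(F_i)/u'$ generate an ideal of order $\nu_\cJ(y)$. Hence the residue of $\tau(F)/u'$ has an initial form $\Phi$ of degree $\nu_\cJ(y)>0$, and $\Phi\in\Sym W_\Omega$.

On the other hand, $\tau(F)=P(\ell+\rho\eta)$, where the series $\eta_i$ has no constant term and has linear part $d\ell_i$. The $d_x\ell_i$ are independent, so the $\eta_i$ are part of a system of formal coordinates in $\xi$. Consequently $\Phi$ is a polynomial in the $d_x\ell_i$. A nonzero derivative of $\Phi$ of degree one lies both in $W_\Omega$ and in the span of the $d_x\ell_i$. This span is a generic subspace of dimension $m-c+1$, while $W$ is defined over $k$. The claim follows.

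\emph{The restrictions to $H$.} Work first over $\Omega$. Let $g_1,\dots,g_c$ be generic elements of $\fa=\cD^{\nu-1}\cK$, and put $z_i=\rho^{\nu-1}g_i/u$. The claim gives the rank in (1), and transversality follows since the $\delta_j$ are tangent to $D$. Outside $D$ the map $\pi$ is an open immersion and $z_i/g_i$ is a unit. So the germ $H$ maps birationally to a component $V$ of $Z(\fa,\dots,\fa)$.

Let $\fb\in\cB_\nu(\cK)$ be nonzero on $V$, let $g$ be a generic element of $\fb$, and now let $F$ be the function attached to $Z(\fa,\dots,\fa,\fb)=\sum n_{V'}V'$. This cycle is at least $\operatorname{div}(g_{|V})$, and $F=\prod F_{V'}^{n_{V'}}$ with $F_{V'}$ vanishing on $V'$. Along a prime divisor of the normalization of $V$ lying over $V'$ we thus have $\ord g\le n_{V'}\le\ord F$. Hence $g$ divides $F$ on the normalization of $V$, and therefore on $H$.

At $y$ the pull-back of $\Ch(\fa,\dots,\fa,\fb)$ is a factor of $\cJ_{c+1}\cO_{X'}$, so it is generated by a monomial dividing $\rho^N$. It is integral over the ideal of the $F_i$, and being principal it equals that ideal. Since the $\omega_i$ are independent over $k$, the function $F$ is this monomial times a unit. So $g_{|H}$ is a monomial dividing $\rho^N$. The coefficients of $g$ are generic over the field of definition of $H$, so this monomial divides every generator of $\fb\cO_H$. This proves (2) over $\Omega$.

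Statements (1) and (2) amount to the nonvanishing of a minor and finitely many equalities of ideals in $\cO_{X',y}(\lambda)$, where $\lambda$ denotes the coefficients of the $g_i$. They persist when $\lambda$ is given general values in $k$.
\end{proof}

\subsection{The Newton polygon along $H$}

Keep the notation of Lemma \ref{le:contact}. For $0\le a\le\nu$ let $M_a$ be the monomial in $e_1,\dots,e_s$, or zero, which generates $\fk_a\cO_H$. Then $M_\nu=1$, $M_a(y)=0$ for $a<\nu$, and every nonzero $M_a$ divides $\rho^{2N}$. We allow rational exponents in monomials $e^\sigma$, order exponent vectors coordinatewise, and put $e^\infty=0$.

\begin{lemma}\label{le:newton}
There are an affine neighborhood $U$ of $y$ and exponents $\sigma_1\le\dots\le\sigma_\nu$ in $\QQ^s_{\ge0}\cup\{\infty\}$ with the following properties.
\begin{enumerate}
\item Each finite $\sigma_i$ has a common denominator at most $N$, and $e^{\sigma_i}$ divides $\rho^{2N}$. The monomial $e^{(\nu-a)\sigma_1}$ divides $M_a$ for every $a<\nu$, and equals $M_a$ for some $a<\nu$.
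\item For every real valuation $v$ nonnegative on $\cO(U)$ and every real $t\le\min_iv(z_i)$,
$$\min_{a\le\nu}\bigl(v(\fk_a)+at\bigr)=\sum_{i=1}^\nu\min\bigl(v(e^{\sigma_i}),t\bigr).$$
\item Let $(X'',\rho w)$ be a later model such that $w$ divides all $z_i$ over $U$. Then over $U$ the ideal $\cK^{\rho w}$ is generated by the monomials $uw^aM_a$. It is principal at a point $y'$, with $\nu_\cK(y')=\nu$, if and only if all $z_i/w$ and all $M_a/w^{\nu-a}$, $a<\nu$, are regular and vanish at $y'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_a$ be the exponent vector of $M_a\neq0$ and $|p_a|$ its coordinate sum. Let $a_0<\dots<a_h=\nu$ be the abscissas of the vertices of the lower convex hull of the points $(a,|p_a|)$. The ideals \eqref{eq:compare} are principal on $H$. After cancelling powers of $\rho$ and $u$, this says that the vectors
$$(a''-a)p_{a'}\qquad\text{and}\qquad(a''-a')p_a+(a'-a)p_{a''}$$
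are comparable. An inequality between their coordinate sums therefore holds coordinatewise. It follows that the piecewise linear interpolation $\hat p_a$ of $p_{a_0},\dots,p_{a_h}$ is convex in each coordinate, and that $\hat p_a\le p_a$. Put $\sigma_i=\hat p_{\nu-i}-\hat p_{\nu-i+1}$ for $i\le\nu-a_0$, and $\sigma_i=\infty$ otherwise. This gives (1), and the formula in (2) with $M_a$ in place of $\fk_a$.

To compare $\fk_a$ with $M_a$, write $(z)=(z_1,\dots,z_c)$ and define
$$\fn_\nu=\cO,\qquad\fn_a=(M_0,\dots,M_a)+(z)\fn_{a+1}.$$
We prove by descending induction on $a<\nu$ that, at $y$,
\begin{equation}\label{eq:n}
\fn_a=\fk_0+\dots+\fk_a+(z)\fn_{a+1}.
\end{equation}
The ideals $\fk_0+\dots+\fk_a$ and $(M_0,\dots,M_a)$ agree modulo $(z)$. So it suffices to show that an element $f$ of their sum which lies in $(z)$ lies in $\mathfrak q=(z)\fn_{a+1}$. The $\delta_j$ preserve monomial ideals, so \eqref{eq:leibniz} and the inductive hypothesis give $\delta_jf\in\fn_{a+1}$.

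By Lemma \ref{le:contact}(1) there are $\cO$-linear combinations $\delta'_i$ of the $\delta_j$ such that $(\delta_i'z_j)$ is the identity matrix. The field $\varepsilon=\sum z_i\delta'_i$ preserves $\mathfrak q$, satisfies $\varepsilon f\in\mathfrak q$, and acts on $(z)^j/(z)^{j+1}$ as multiplication by $j$. Hence $f\in\mathfrak q+(z)^j$ with $j\ge1$ implies $f\in\mathfrak q+(z)^{j+1}$. Krull's intersection theorem gives $f\in\mathfrak q$, proving \eqref{eq:n}. Choose $U$ so that all these identities hold on it.

For $t\le0$ both sides of (2) equal $\nu t$. For $0\le t\le\min v(z_i)$ we have $v((z)\fn_{a+1})+at\ge v(\fn_{a+1})+(a+1)t$. So the minimum of $v(\fn_a)+at$ equals that of $v(M_a)+at$ by definition, and that of $v(\fk_a)+at$ by \eqref{eq:n}. This proves (2).

In (3) the same argument gives $\sum w^a\fk_a=\sum w^a\fn_a=\sum(w^aM_a)$. Finally, $\cK^{\rho w}$ is principal at $y'$ with $\nu_\cK(y')=\nu$ exactly when $\fk_a\subset\fm_{y'}w^{\nu-a}$ for all $a<\nu$. Since $z_i\in\fk_{\nu-1}$, \eqref{eq:n} shows that this is equivalent to $\fn_a\subset\fm_{y'}w^{\nu-a}$ for all $a<\nu$, which is the stated condition.
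\end{proof}

\section{Resolution algorithm}

\subsection{Order reduction}

Denote by $D_1,D_2,\dots$ the strict transforms of the exceptional divisors, in their order of creation. A \emph{corner} is a connected component of some $D_j\cap D_{j'}$, $j<j'$. The \emph{size} of an irreducible component $G$ of $D$ is $|G|=\ord_G\rho$.

The algorithm starts with $(X,1)$ and runs through phases $c=m,m-1,\dots,1$. Each phase consists of rounds. Put $\cK=\cK_c$. Before each round of phase $c$ the following condition holds:
\begin{itemize}
\item[$(*_c)$] $\cK^\rho$ is locally principal, and at every point with $\nu_\cI\ge\theta$ the ideal $\cJ_{c+1}\cO_{X'}$ is generated by a monomial dividing $\rho^N$.
\end{itemize}
The model $(X,1)$ satisfies $(*_m)$. Call a point \emph{active} if $\cK^\rho$ is principal there, $\nu_\cI\ge\theta$ and $\nu_{\cJ_c}>0$. If there is no active point, the phase ends; for $c>1$, Lemma \ref{le:nu} then gives $(*_{c-1})$.

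Otherwise we perform a round. Let $\nu$ be the maximum of $\nu_\cK$ on the active points. Throughout the round $\nu$ is fixed, and $S$ denotes the set of active points of the \emph{current} model at which $\nu_\cK=\nu$. Its initial value $S_0$ is closed.

\medskip
{\bf Step A. Blow-ups along the maximal contact.} Repeat the following while $S\ne\emptyset$. If some irreducible components of $\overline S$ are not contained in $D$, take their union as center. Otherwise take the least $j$ such that $D_j$ contains a component of $\overline S$, and take the union of the components contained in $D_j$. Apply operation (A).

\medskip
{\bf Step B. Blow-ups of corners.} Let $C$ be a corner lying over $S_0$. The monomial valuations along $C$ form a two-dimensional cone. For each such valuation $v$ define $t_1(v)\ge\dots\ge t_\nu(v)\ge0$ by
\begin{equation}\label{eq:t}
\min_{a\le\nu}\bigl(v(\cK_{[a]})-at\bigr)=v(\cK_{[\nu]})-\sum_{i=1}^\nu\max\bigl(t,t_i(v)\bigr)\qquad(t\ge0),
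\end{equation}
where the $\cK_{[a]}$ are formed on the current model. We shall see that $t_i=\max(0,L_i)$ for a linear function $L_i$. Call $C$ \emph{$i$-mixed} if $t_i$ is not linear. Then $t_i$ determines $L_i$, which takes values $p>0$ and $-p'<0$ on the two divisors. The \emph{weight} of $C$ is $p+p'$.

For $i=1,\dots,\nu$ in turn, perform the following \emph{pass}. While there are $i$-mixed corners, take their largest weight, and then the lexicographically least pair $(j,j')$ at which it occurs. Apply operation (B) to all $i$-mixed components of $D_j\cap D_{j'}$ of that weight.

\begin{proposition}\label{pr:round}
A round is well defined and finite. Its centers are smooth, lie over $S_0$, and have snc with the union of $D$ and the strict transform of $E$. Each component of a center of Step A lies in at most one component of $D$. After the round $(*_c)$ holds, and $\nu_\cK<\nu$ at all active points.
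\end{proposition}

\begin{proof}
By Lemma \ref{le:nu}(3), active points lie over active points. So $S$ always lies over $S_0$, and the model is unchanged outside $S_0$. Fix $y\in S_0$ and apply Lemmas \ref{le:contact} and \ref{le:newton}. By semicontinuity and additivity, after shrinking $U$, every point $y'$ over $U$ with $\nu_\cK(y')=\nu$ satisfies
\begin{equation}\label{eq:factors}
\nu_\cJ(y')=\nu_\cJ(y)\quad\text{for $\cJ=\cI$, $\cJ=\cJ_c$ and the ideals of the divisors in $E$.}
\end{equation}
In particular such a point is active. Thus Lemma \ref{le:newton}(3) describes $S$ over $U$. Here $w$ is the factor by which $\rho$ has been multiplied during the round.

\emph{Step A.} Put $\alpha=\sigma_1$. If $\alpha=\infty$, then $S=H$ on $U$. It is blown up at once, after which $(z)=(w)$ and $S$ is empty over $U$.

Suppose that $\alpha$ is finite. We claim that at each moment $w$ divides the $z_i$, and $H'=V(z_1/w,\dots,z_c/w)$ maps isomorphically to $H$. Moreover, along $H'$ the $z_i/w$ and the $e_j$ are part of a coordinate system, the $e_j$ define the components of $D$, and $w=e^\beta$ with $0\le\beta\le\lceil\alpha\rceil$. This holds at the start, with $\beta=0$. Whenever it holds, Lemma \ref{le:newton}(1),(3) shows that $S$ consists of the points of $H'$ where $e^{\alpha-\beta}$ is regular and vanishes. Hence
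$$\overline S=\bigcup_{\beta_j<\alpha_j}H'\cap V(e_j).$$
Each term lies in exactly one exceptional divisor, and different terms lie in different ones. So the next center is empty over $U$ or is one of these terms. Blowing it up reproduces the description, with $\beta_j$ increased by one. This proves the claim, and Step A ends with $\beta=\lceil\alpha\rceil$.

\emph{The divisor $E$.} Include local equations $x_i$ of the divisors in $E$ among the coordinates on $X$. Then $(x_i)^\rho=(x_i,\rho)$. At a point where this ideal is principal there are two cases. Either $x_i$ is a monomial and the strict transform is absent, or $x_i/\rho$ vanishes at the point and $\delta_j(x_i/\rho)$ takes the value $\partial_jx_i$ there. So $D$ and the strict transform of $E$ have snc as long as these ideals are principal.

They are principal at the start of the round, since $(x_i)$ is locally a factor of $\cK$. If $\nu_{(x_i)}(y)=0$, then $x_i$ remains a monomial over $U$. If $\nu_{(x_i)}(y)=1$, then by \eqref{eq:factors} the function $x_i/\rho$ vanishes on $S$, hence on each center of Step A. It therefore remains regular after operation (A). So a center of Step A has snc with $D$ and is locally contained in every component of the strict transform of $E$ which it meets. Hence it has snc with their union. The centers of Step B are strata of this union.

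\emph{Step B.} The current $\cK_{[a]}$ is $uw^a\fk_a$. Lemma \ref{le:newton}(2), with $v(w)-t$ in place of $t$, shows that \eqref{eq:t} holds for every monomial valuation over $U$, with
$$t_i(v)=\max(0,L_i(v)),\qquad L_i(v)=v(w/e^{\sigma_i}).$$
If $\sigma_i=\infty$, then $t_i=0$. A divisor on which $L_i>0$ divides $w$, so it lies over $S_0$. Therefore, over $U$, the $i$-mixed corners are exactly the intersections of two divisors on which $L_i$ has opposite signs. The value of $L_i$ on a new divisor is the sum of its values on the two old ones. By the choice of the weight, these are the largest and the smallest values among the divisors through any point of the center. The pass is thus finite by the combinatorial Lemma \ref{le:toric} below. Later passes create no new $i$-mixed corners.

At the end, every $t_i$ is linear on the cone of monomial valuations at each point over $U$. Taking $t=0$ in \eqref{eq:t}, we see that $v\mapsto v(\cK^\rho)$ is linear there. The ideal $\cK^\rho$ is generated by monomials, by Lemma \ref{le:newton}(3), so it is principal. The second part of $(*_c)$ persists by Lemma \ref{le:nu}(3).

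Finally, suppose that $\nu_\cK(y')=\nu$ at a point $y'$ over $U$ at the end of the round. Step B does not change $w$. By Lemma \ref{le:newton}(3) all $z_i/w$ vanish at $y'$, so $\alpha$ is finite and $w=e^{\lceil\alpha\rceil}$ at $y'$. But some $M_a$ with $a<\nu$ equals $e^{(\nu-a)\alpha}$, which divides $w^{\nu-a}$. So $M_a/w^{\nu-a}$ cannot be regular and vanish at $y'$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:order}(1),(2)]
Each phase has at most $N$ rounds. At the end of phase $1$ we have $\nu_\cI<\theta$ everywhere, since $\cI$ is a factor of $\cJ_1$. So (1) follows from Lemma \ref{le:nu} and Proposition \ref{pr:round}.

The ideals $\cJ_c$, the functions $\nu_\cJ$ and $t_i$, and the closures $\overline S$ commute with smooth morphisms and with field extensions. The number $N$ does not enter the choice of the centers. Under a smooth pull-back, a center becomes either empty or the center which the same rule selects upstairs. The additional phases $c>m$ upstairs are empty. Hence the sequence is canonical.

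For (2), define $\kappa(G)=1+\sum\kappa(G')$, where $G'$ runs over the components of $D$ containing the component of the center which produces $G$. The controlled transform is obtained by dividing the pull-back of $\cI$ by $\sum\mu\kappa(G)G$. By induction along the sequence, it suffices to show that $\ord_G\cI\ge\mu\kappa(G)$ for all $G$. We prove
$$\kappa(G)\le2|G|-1,\qquad 2\ord_G\cI\ge\theta|G|.$$
In Step A a general point of each component of the center is active. If the component is not contained in $D$, then $|G|=\kappa(G)=1$ and $\ord_G\cI\ge\theta$. If it lies in $G'$, then $|G|=|G'|+1$ and $\kappa(G)=\kappa(G')+1$. At an active point $\cI\cO_{X'}\subset\cI^\rho\subset(\rho^\theta)$, so $\ord_G\cI\ge\theta|G'|\ge\theta|G|/2$. In Step B we have $|G|=|G'|+|G''|$, $\kappa(G)=\kappa(G')+\kappa(G'')+1$, and $\ord_G\cI\ge\ord_{G'}\cI+\ord_{G''}\cI$. Both inequalities follow by induction. For $\theta\ge4\mu$ they give $\ord_G\cI\ge2\mu|G|\ge\mu\kappa(G)$.
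\end{proof}

\subsection{Principalization and embedded desingularization}\label{ss:princ}

Theorem \ref{th:order} with $\theta=1$ and $E=\emptyset$ is a canonical principalization. Apply it to the ideal of a reduced subvariety $Y$ of pure codimension $h\ge1$. Near a smooth point of $Y$, the pair $(X,Y)$ is smooth over $(\bA^h,0)$. For that pair the first center must be the origin. By canonicity, the first center which meets the smooth locus of $Y$ coincides with $Y$ near all of that locus. At this moment the strict transform of $Y$ is a union of components of the center. It is therefore smooth and transversal to the exceptional divisor, and we stop just before this blow-up.

\subsection{Resolution of marked ideals}\label{ss:marked}

We use two parts of the classical algorithm, from \cite{Wlod} and \cite[\S3]{BGMW}. Write a nonzero $\cI$ as a monomial in the components of $E$ times its nonmonomial part. Let $\bar\mu$ be the maximal order of the nonmonomial part on the support.

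\begin{enumerate}
\item[(I)] (Steps 1 and 2a of \cite{BGMW}.) Suppose that a canonical resolution of marked ideals is given in dimensions less than $m$, and that $\bar\mu>0$. Then there is a canonical multiple blow-up which lowers $\bar\mu$ or empties the support. One forms the coefficient ideal of the homogenized companion ideal, whose mark is at most $(\mu\bar\mu)!$. One then resolves successively at most $m+1$ restrictions of its transforms: at most $m$ to intersections of divisors in $E$, and one to a disjoint union of local hypersurfaces of maximal contact. The proof uses nothing about the given resolution except its canonicity.
\item[(II)] (Step 2b of \cite{BGMW}.) If $\bar\mu=0$, there is a canonical resolution whose centers are components of intersections of divisors in $E$. The rule depends only on the order of these divisors and on their exponents. Each blow-up lowers the order of the ideal at all points over its center.
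\end{enumerate}

Define a resolution of $(X,\cI,E,\mu)$ by induction on $m$ as follows.

\smallskip
{\bf Step 0.} Blow up, and so remove, the components of $X$ on which $\cI=0$. This settles the case $m=0$.

{\bf Step 1.} Apply Theorem \ref{th:order} with $\theta=4\mu$. This is a multiple blow-up, after which $\bar\mu<4\mu$.

{\bf Step 2.} Apply (I), with the present algorithm in lower dimensions, until $\bar\mu=0$ or the support is empty. This takes at most $4\mu$ applications.

{\bf Step 3.} Apply (II).
\smallskip

Every step is canonical. If $\mu=1$, $E=\emptyset$ and $\cI$ has order at most one, then Step 1 is empty. The algorithm then reduces to the resolution of $(\cI_{|H},1)$, where $H$ is any local smooth hypersurface whose equation lies in $\cI$. Induction on the codimension gives the compatibility with closed embeddings asserted in Theorem \ref{th:marked}.

\section{Bounds on multiplicities and on the number of blow-ups}

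\subsection{The degrees of the auxiliary ideals}

\begin{lemma}\label{le:closure}
Let $\fa\subset k[x_1,\dots,x_n]$ be a nonzero ideal generated in degree at most $d$, where $d\ge2$. Its integral closure $\bar\fa$ is generated in degree at most $d^{\,2^{O(n)}}$. With $h=nd^n+1$, we have $g\in\bar\fa$ if and only if $g^h\in\fa^{h-n}$.
\end{lemma}

\begin{proof}
Let $\mathfrak j_t$ be the multiplier ideal of $\fa^t$. Extend $\fa$ to an ideal on $\mathbf P^n$ generated by forms of degree $d$. Nadel vanishing and Castelnuovo--Mumford regularity show that $\mathfrak j_t$ is generated in degree at most $td$ \cite[\S9.4]{Laz}. Multiplier ideals depend only on the integral closure, so Skoda's theorem \cite[\S9.6]{Laz} gives
$$\mathfrak j_n=\fa\,\mathfrak j_{n-1}=\bar\fa\,\mathfrak j_{n-1}.$$
Conversely, $g\,\mathfrak j_{n-1}\subset\fa\,\mathfrak j_{n-1}$ implies $g\in\bar\fa$ by the determinant trick. Hence $\bar\fa=\mathfrak j_n:\mathfrak j_{n-1}$. Hermann's bound for linear systems over polynomial rings \cite{He} gives the first assertion.

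If $g\in\bar\fa$, then $g^h\in\fa^{h-n}$ by the Brian\c con--Skoda theorem. If $g\notin\bar\fa$, then $v(g)\le v(\fa)-1$ for some Rees valuation $v$ of $\fa$. We have $v(\fa)\le d^n$ by the B\'ezout inequality for distinguished subvarieties \cite[\S10.5]{Laz}. Thus $hv(g)<(h-n)v(\fa)$.
\end{proof}

For smooth $X\subset\bA^n$, the integral closure of an ideal on $X$ is the restriction of the integral closure of its preimage in $k[x]$. This can be checked on completed local rings, where $\bA^n$ retracts onto $X$.

\begin{lemma}\label{le:N}
Under the hypothesis of Theorem \ref{th:order}(3), all $\cJ_c$ and $\cK_c$ are generated on each chart in degree at most $d^{\,2^{O(mn)}}$, and one can take $N\le d^{\,2^{O(mn)}}$.
\end{lemma}

\begin{proof}
Suppose that $\cK_c$ is generated in degree at most $d_c\ge d$. Since $\deg X\le d^n$, B\'ezout's inequality bounds the order of $\cK_c$ by $d_c^{\,n+1}$. The vector fields on $X$ are generated by fields whose coefficients are Jacobian minors, of degree at most $nd$. So $\cJ_{c+1}$ has $d_c^{O(n)}$ nontrivial factors, and the ideals entering them are generated in degree $d_c^{O(n)}$. By B\'ezout again, the cycles $Z(\mathbf a)$ and the functions $F$ have degree $d_c^{O(n^2)}$. Lemma \ref{le:closure} allows us to take $d_{c+1}=d_c^{\,2^{O(n)}}$. Iterate this $m$ times.
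\end{proof}

\subsection{The effect of one pass}

\begin{lemma}\label{le:toric}
Let $L$ be an integral linear form on $\ZZ^s$, $s\le m$, whose values on the standard basis are at most $M\ge1$ in absolute value. When $L$ takes both signs on the current basis, a \emph{move} chooses basis vectors with the largest and the smallest value and replaces one of them by their sum. In any sequence of moves starting from the standard basis, every vector has coordinate sum at most $(2M)^{m+2}$. In particular the sequence is finite.
\end{lemma}

\begin{proof}
Let $p$ and $-p'$ be the largest and smallest values, and let $P=\max(p,p')$. The new value $p-p'$ lies strictly between them, so $p$ and $p'$ never increase. Cut a finite sequence of moves into \emph{runs}. A move with $p=p'$ is a run by itself. The other runs are the maximal intervals with $p>p'$, or with $p<p'$.

Consider a run with $p>p'$, starting with the value $P$. Let $p^*$ be the value of $p'$ at its last move. Every vector created in this run has positive value. It is the sum of one positive vector and $h$ negative vectors, all present at the start of the run, the latter having values at most $-p^*$. Hence $h<P/p^*$. The next run starts with a value $P^+\le p^*$; put $P^+=1$ after the last run. So the largest coordinate sum is multiplied by at most $2P/P^+$. The same bound holds for the other runs. If there are $R$ runs, the total factor is at most $2^RM$.

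For each $Q=M/2^j\ge1$, consider the moves with $Q/2<P\le Q$. If both $p$ and $p'$ exceed $Q/2$, the move lowers the number of basis vectors with $|L|>Q/2$. Such moves come first, so there are at most $m$ of them. The remaining moves lie in one run, by the monotonicity of $p$ and $p'$. Therefore $R\le(m+1)\log_2(2M)$, which gives the bound. Each move increases the total coordinate sum, so the sequence is finite.
\end{proof}

\subsection{The length of the order reduction}\label{ss:length}

\begin{proof}[Proof of Theorem \ref{th:order}(3)]
Let $B\ge2N+1$ exceed the number of blow-ups performed so far and all sizes $|G|$. We estimate the growth of $B$.

In Step A we have $\lceil\alpha_j\rceil\le2NB\le B^2$ by Lemma \ref{le:newton}(1). Apart from one initial blow-up, each old $D_j$ starts a chain of at most $B^2$ blow-ups, each of which raises the size by one. So $B$ can be replaced by $B^4$.

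At the start of a pass of Step B, both $w$ and $e^{\sigma_i}$ divide $\rho^{2N}$. Thus $|L_i(G)|\le B^2$. Locally these values have a common denominator at most $N$, and Lemma \ref{le:toric} applies with $M=B^3$. Over a neighborhood of a point, the pass is a sequence of star subdivisions of the cone spanned by the divisors through that point. Every new ray has coordinate sum at most $Q=(2B^3)^{m+2}$, so the sizes stay below $QB$.

To count the blow-ups, define the \emph{type} of a point at the start of the pass to be the list of indices $j$ of the divisors $D_j$ through it, together with the values of $L_i$ on them. There are $B^{O(m)}$ types. Whether a corner belongs to a given center depends only on its two indices and its two values. By induction, points of the same type undergo the same subdivisions at the same moments. A blow-up is therefore determined by a type and a new ray, and there are at most $B^{O(m)}(Q+1)^m$ blow-ups. So $B$ can be replaced by $B^{O(m^2)}$.

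There are at most $mN$ rounds, each consisting of Step A and at most $N$ passes. At the end $\log\log B=O(mN^2\log(m+1))$. Now apply Lemma \ref{le:N}.
\end{proof}

\section{Complexity in terms of Grzegorczyk's classes}

\subsection{The classes and the basic operations}

We use the following properties of the classes $\cE^j$ \cite{Gr}. They are closed under composition. Functions in $\cE^2$ are polynomially bounded. The class $\cE^3$ of \emph{elementary} functions contains all towers of exponentials of fixed height. If $\Phi\in\cE^3$, then the iteration $(t,x)\mapsto\Phi^{\circ t}(x)$ belongs to $\cE^4$.

It suffices to bound the number $A$ of steps when arithmetic operations and zero tests in $\QQ$ have unit cost. Indeed, all numbers then have bit size at most $2^{O(A)}b$, so the complexity is at most $b^{O(1)}2^{O(A)}$.

Gr\"obner bases, eliminations, sums, products, quotients, saturations and radicals of ideals can be computed at elementary cost. For input of degree $d'\ge2$ in $n'$ variables, the resulting ideals are generated in degree at most $d'^{\,\epsilon(n')}$, where $\epsilon$ is elementary \cite{He,Du,KL,Lap}. We call these the \emph{basic operations}. By linear algebra we keep only a basis of the elements of the ideal up to this degree.

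\subsection{Complexity of the order reduction}

\begin{proof}[Proof of Theorem \ref{th:order}(4)]
The ideal $\cI_E$ is generated in degree at most $ld$. So Section 4 gives elementary bounds, known in advance, for the degrees of the $\cK_c$, for $N$, for the length $r$ and for all sizes $|G|$.

First we compute the $\cK_c$. The cycle $Z(\mathbf a)$ is the cycle of the scheme obtained from $X$ by alternately saturating with respect to $\fa_i$ and adjoining a generic element of $\fa_i$. Indeed, after the saturation this element is not a zero divisor, and \cite[Lemma 1.7.2]{Fu} applies. The polynomial $P$ is the characteristic polynomial of $\ell_0$ on the coordinate ring of this scheme, taken over the field of rational functions in $\ell_1,\dots,\ell_{m-c}$ and the generic coefficients.

By Lemma \ref{le:closure}, the integral closure of the resulting ideal $\fa$ is generated by the polynomials $g$ of bounded degree with $g^h\in\fa^{h-n}$. Reduction modulo a Gr\"obner basis turns this condition into polynomial equations in the coefficients of $g$. Their zero set is a linear space, which we find by taking a radical. The degrees of all the inputs are bounded in advance, so the total cost is elementary.

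Next we perform the blow-ups. We store each chart as a closed subvariety of an affine space, with its map to $X$ and the ideals of the divisors and of $\rho$. On the open sets defined by suitable Jacobian minors, a smooth center is cut out by at most $m$ of its generators. So a blow-up adds at most $m+1$ variables, and the number of variables stays below $n+(m+1)r$.

Each center is found by basic operations. The locus where an ideal $(f_1,\dots,f_h)$ is principal is the complement of the common zeros of the quotients $(f_i):(f_1,\dots,f_h)$. On this locus, the quotients $\cJ_{[a]}:\cJ^\rho$ determine $\nu_\cJ$. Saturations and radicals then give $\overline S$ and the center of Step A.

In Step B, the function $L_i$ on a corner is determined by the numbers $v(\cK_{[a]})$ for integral weights $v$ of elementary size, because its coefficients have elementary numerators and denominators. These numbers are at most $2Nv(\rho)$: the $\delta_j$ do not lower a monomial valuation, so $v(\cK)=v(\cK^\rho)\le Nv(\rho)$. To test $v(\cK_{[a]})\ge h$ on a component of $D_j\cap D_{j'}$, take the ideal generated by the monomials of weight at least $h$ in these two divisors. The inequality holds exactly when its quotient by $\cK_{[a]}$ does not vanish identically on that component.

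These operations are nested to a depth bounded in advance. Hence one blow-up raises the degrees at most to a fixed elementary power $\epsilon'$, and the whole sequence raises them at most to the power $\epsilon'^{\,r}$. The degrees thus remain elementary. So do the number of generators, the factor by which each blow-up multiplies the number of charts, and the total cost. The transition maps are composites of the given ones with the birational maps of the blow-ups, and obey the same kind of bound.
\end{proof}

Together with \S\ref{ss:princ} this proves Theorem \ref{th:princ}, except for its last sentence.

\begin{example}
Fix $m\ge2$. Let $X\subset\bA^n$ be given by $x_{i+1}=x_i^d$ for $m\le i<n$, and let $\cI=(x_1,x_n)$. Then $X\simeq\bA^m$ and $\cI=(x_1,x_m^{d^{n-m}})$. Localize at the generic point of $V(x_1,x_m)$. Smooth blow-ups become isomorphisms or blow-ups of closed points of regular surfaces. The ideal has a chain of $d^{n-m}$ infinitely near base points, which must be blown up one after another. Every principalization by smooth blow-ups therefore has length at least $d^{n-m}$. This is not polynomially bounded in $d$ and $n$, which completes the proof of Theorem \ref{th:princ}.
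\end{example}

\subsection{Complexity of the resolution of marked ideals}

\begin{proof}[Proof of Theorem \ref{th:marked}]
It remains to estimate the algorithm of \S\ref{ss:marked}. Consider first the monomial case (II), with $h$ divisors and maximal order $M$. Define the type of a point by the indices and exponents of the divisors through it. A chain of points lying over one another meets at most $M$ centers, and each time there are at most $2^m$ possibilities for the set of divisors through the next point. As in \S\ref{ss:length}, the initial type and these choices determine the moments at which the chain meets a center. So the length is at most $((h+1)(M+1))^m2^{m(M+1)}$, and the cost is elementary.

Let the \emph{size} of the current data bound $d,n,l,q$, the marks, and the number of blow-ups already constructed. The algorithm is a succession of operations of the following kinds:
\begin{itemize}
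\item Step 0, an order reduction, or a resolution in the monomial case;
\item formation of the marked ideal in (I), and of its restrictions to intersections of divisors or to hypersurfaces of maximal contact;
\item transfer of an already constructed sequence of blow-ups to the ambient variety, with the transforms of the marked ideals.
\end{itemize}
Each has elementary cost and elementary output size. For the second kind see also \cite[\S5]{BGMW}; for the third, the length of the sequence is part of the size. Fix an increasing $\Phi\in\cE^3$, with $\Phi(x)\ge x$, which bounds both quantities for all these operations.

By Step 1, the number of operations is bounded in terms of $m$ and $\mu$ alone. For an absolute constant $C$, it is at most $R(m,\mu)$, where
$$R(0,\mu)=C,\qquad R(m,\mu)=4\mu(m+1)\Bigl(R\bigl(m-1,(4\mu^2)!\bigr)+C\Bigr).$$
Let $\mu_m$ be the $m$-th iterate of $\mu\mapsto(4\mu^2)!$. It belongs to $\cE^4$ as a function of $(m,\mu)$, and $R(m,\mu)$ is bounded by an elementary function of $m$ and $\mu_m$. For an input of size $x$ the total cost is at most
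$$R(m,\mu)\cdot\Phi^{\circ R(m,\mu)}(x).$$
This is bounded by a function of $\cE^4$. For fixed $m$ and $\mu$ it is a constant times a fixed iterate of $\Phi$, and so belongs to $\cE^3$.
\end{proof}

\end{document}
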